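\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{rema}[theo]{Remark}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\osc}{\mathrm{osc}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}

\title{\textbf{Rate of growth of a random walk with local memory}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider one-dimensional self-interacting random walks whose transition probabilities are an arbitrary elliptic function of the history near the current position, and become those of a centred walk once this neighbourhood has been visited often enough. We prove that all these walks share the phase diagram of the cookie random walk. Their behaviour is governed by two numbers $\delta_+$ and $\delta_-$, which depend continuously on the interaction. Escape to $+\infty$ is possible if and only if $\delta_+>1$. The position is then of order $n^{\delta_+/2}$ with a Mittag-Leffler limit if $\delta_+<2$, ballistic with stable fluctuations if $2<\delta_+<4$, and ballistic with Gaussian fluctuations if $\delta_+\ge4$. If both numbers are smaller than $1$, the scaling limit is a perturbed Brownian motion. The proof needs neither a Ray--Knight theorem nor monotonicity.
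\end{abstract}

\noindent{\small{\bf A.M.S. Classification.} 60K35, 60F05, 60K05}

\section{Introduction}

Let us fix a finite set $\Gamma$. Our walks live on $\Z\times\Gamma$, and $\{x\}\times\Gamma$ is called \emph{column} $x$. We first choose a Markov kernel $p$, invariant under horizontal shifts, whose steps stay in the same column or go to an adjacent one. The ordered pairs $(v,w)$ with $p(v,w)>0$ are the \emph{edges}. We assume that each column is strongly connected by its inner edges, that edges lead from it to both its neighbours, and that the $p$-walk has zero speed. There is then a $p$-harmonic function $h$ such that $h(x,i)-x$ depends only on $i$. We write $\sigma^2>0$ for the asymptotic variance of the $p$-walk.

Fix also an integer $M\geq1$. A column is \emph{full} once every edge issuing from it has been used at least $M$ times. Its \emph{record} is the chronological list of the steps having an endpoint in it, stopped when it becomes full. A \emph{walk with local memory} is a process $X$, started in column $0$ with empty records, whose steps are drawn according to a \emph{rule} $q$. This rule is any shift-invariant function of the current position and of the records of the current column and its two neighbours, subject to two conditions:
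\begin{itemize}
\item[(H1)] $q$ is carried by the edges issuing from the current position, and gives each of them a probability at least $\kappa>0$;
\item[(H2)] $q=p$ when the three columns are full.
\end{itemize}
We denote by $\bar X_n$ the column of $X_n$. This class contains the uniformly elliptic cookie random walks with bounded i.i.d.\ stacks, under the averaged law. It contains the walks on cylinders with once-reinforced edges or vertices. By grouping sites into columns, it also contains every shift-invariant elliptic walk on $\Z$ with bounded steps which reacts to the local times, truncated at $M$, within a bounded distance, and moves like a fixed centred irreducible walk when these all equal $M$.

The nearest neighbour cookie walk on $\Z$, introduced by Benjamini and Wilson \cite{BW} and Zerner \cite{Z1}, is well understood. Let $\delta\ge0$ be the mean total drift of the cookies at a site.
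\begin{itemize}
\item The walk is transient if and only if $\delta>1$, and has positive speed if and only if $\delta>2$ \cite{Z1,BS1,KZ}.
\item For $1<\delta\le2$, its rate of growth was found by Basdevant and Singh \cite{BS2}, whose parameter is $\alpha=\delta-1$.
\item The fluctuations for $\delta>2$ were obtained by Kosygina and Zerner \cite{KZ} and Kosygina and Mountford \cite{KM}, and the recurrent scaling limits by Dolgopyat and Kosygina \cite{DK}.
\end{itemize}
These limit theorems rest on a branching process with migration, which describes the local times. Ray--Knight theorems play the same role for other nearest neighbour models \cite{To,KMP,KMMP}. They are no longer available when the graph has cycles, or when the step from a site depends on what happened at other sites. For non-negative cookies, the transience threshold was nevertheless found on strips \cite{Z2} and with long jumps \cite{DP}, and Dolgopyat \cite{Do} obtained the diffusive limit on strips. These proofs use another special feature of cookies: the total drift stored at a site is known in advance. For a general rule, the drift delivered by a column depends on the way the walk explores it. Already for the once-reinforced walk on a cylinder \cite{Se}, Kious, Schapira and Singh \cite{KSS} point to the very existence of a mean drift per level as a main difficulty.

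The aim of this paper is to show that none of these features matters. The right parameter is the drift collected during a round trip. Use the rule $q$ in columns $1,\dots,n$ and the kernel $p$ elsewhere. Start from column $0$, and run the walk until it has reached column $n+1$ and then come back to column $0$. Let $R_n$ be the sum of the conditional means of the increments of $h$ over the steps issued from columns $1,\dots,n$. We set
\begin{equation}\label{delta}
\delta_+=\lim_{n\to\infty}\frac{\E[R_n]}{n}.
\end{equation}
Exchanging left and right, and the sign of $h$, defines $\delta_-$.

\begin{theo}\label{th1}
The limits $\delta_+$ and $\delta_-$ exist. For fixed $p$, $M$ and $\kappa$, they are continuous functions of $q$ for the uniform distance. Moreover,
\[
\P\{\bar X_n\to\pm\infty\}>0\quad\Longleftrightarrow\quad\delta_\pm>1 .
\]
If $\max(\delta_+,\delta_-)\le1$, every vertex is a.s.\ visited infinitely often. Otherwise $|\bar X_n|\to\infty$ a.s.
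\end{theo}

For $\nu<1$, let $\cS_\nu$ be a positive strictly stable variable of index $\nu$, so that $\cS_\nu^{-\nu}$ has a Mittag-Leffler law. For $1<\nu<2$, let it be centred, stable of index $\nu$ and totally skewed to the right. Let $\mathcal N$ be standard Gaussian. Our main result is the following.

\begin{theo}\label{th2}
Assume that $\delta_+>1$ and set $\nu=\delta_+/2$. There are constants $c>0$ and, if $\delta_+>2$, $v>0$, such that the following convergences hold in law, conditionally on $\{\bar X_n\to+\infty\}$.
\begin{enumerate}
\item If $1<\delta_+<2$, then $\bar X_n/n^{\nu}\to c\,\cS_\nu^{-\nu}$.
\item If $\delta_+=2$, then $\bar X_n(\log n)/n\to c$.
\item If $2<\delta_+<4$, then $(\bar X_n-vn)/n^{1/\nu}\to-c\,\cS_\nu$.
\item If $\delta_+=4$, then $(\bar X_n-vn)/\sqrt{n\log n}\to c\,\mathcal N$.
\item If $\delta_+>4$, then $(\bar X_n-vn)/\sqrt n\to c\,\mathcal N$.
\end{enumerate}
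One may replace $\bar X_n$ by $\max_{k\le n}\bar X_k$ or by $\inf_{k\ge n}\bar X_k$.
\end{theo}

\begin{theo}\label{th3}
If $\max(\delta_+,\delta_-)<1$, then $(\bar X_{\lfloor nt\rfloor}/\sigma\sqrt n)_{t\ge0}$ converges in law to the solution of
\begin{equation}\label{bmpe}
Y_t=B_t+\delta_+\max_{s\le t}Y_s+\delta_-\min_{s\le t}Y_s ,
\end{equation}
where $B$ is a standard Brownian motion.
\end{theo}

Thus the list of limit laws found by Kesten, Kozlov and Spitzer \cite{KKS} in random environment describes every transient walk with local memory. For cookie walks, $\delta_+=-\delta_-=\delta$ (Remark \ref{cookies}). In general the two parameters are unrelated: think of cookies which push away from the side by which their site was first entered. This is why Theorem \ref{th2} is conditional. Continuity implies that a family of rules cannot go from recurrence to positive speed without passing through every exponent $\nu\in(\frac12,1)$. Let us also say what is left open. We obtain no scaling limit when $\max(\delta_+,\delta_-)=1$, and we have no closed formula for $\delta_\pm$ in general.

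Here is an informal explanation of the exponent. A transient walk uses one unit of drift per column to move forward, and leaves $\alpha=\delta_+-1$ behind. When it backtracks, it behaves like a Brownian motion pushed back with strength $\alpha$ at its minimum. Such a process reaches depth $n$ with probability of order $n^{-1-\alpha}$, and this takes a time of order $n^2$. The difficulty is that the medium met while backtracking was built by the walk itself, with a law that is known only implicitly.

We borrow the drift martingale from Zerner \cite{Z1}, regeneration from Sznitman and Zerner \cite{SZ}, and irreducible bridges from Kesten's work on self-avoiding walks \cite{Ke}. The martingale of Lemma \ref{key} is of Az\'ema--Yor type, and the deduction of Theorem \ref{th3} from the drift estimate follows the scheme of \cite{Do,DK}.

The paper is organized as follows. Section \ref{s2} cuts the trajectory into independent bridges, derives a fixed point equation for their law, and states two estimates on the medium left by the walk. Section \ref{s3} gives the tail of the depth of a backtrack, and Section \ref{s4} the tail of the duration of a bridge. The two estimates are proved in Section \ref{s5}, and the theorems in Section \ref{s6}.

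\section{The bridge decomposition}\label{s2}

\subsection{Notation and first estimates}

The positive constants $C,c,\eps$ may change from one occurrence to the next. A sequence of events is \emph{negligible} if its probability is $O(n^{-k})$ for every $k$, which we write $O(n^{-\infty})$.

An \emph{elliptic walk} is any process whose conditional step distribution satisfies (H1). It follows any given path of length $k$ with conditional probability at least $\kappa^k$. In particular, it leaves its column through a prescribed edge with probability at least $c$, and if it visits one column infinitely often, it visits all vertices infinitely often.

A column is \emph{fresh} until it is visited. It is \emph{exhausted} if it is full together with its two neighbours, and \emph{active} otherwise. Set
\[
D_t=\sum_{s<t}\E\big[h(X_{s+1})-h(X_s)\,\big|\,\mathcal F_s\big],\qquad \cM_t=h(X_t)-D_t ,
\]
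where $\mathcal F_s$ is the past, including the initial records. Then $\cM$ is a martingale with bounded increments. Under the rule $q$, only the steps issued from active columns contribute to the drift $D$. Let $N_x$ be the number of future steps issued from columns $x-3,\dots,x+3$ while $x$ is active.

\begin{lemm}\label{Nx}
For an elliptic walk, and given any past, the variables $N_x$ with $x$ in a given class modulo $7$ are jointly dominated by i.i.d.\ variables with a fixed exponential tail.
\end{lemm}

\begin{proof}
From each vertex of columns $x-3,\dots,x+3$, choose a path which stays in these columns and fills $x-1$, $x$ and $x+1$. Give these paths a common length $k_0$. Attach to $x$ a sequence of coins with success probability $\kappa$, one for each step issued from these seven columns, and cut it into batches of $k_0$ coins. By (H1), the walk can be constructed so that, within a batch, it follows the path chosen from its position at the start of the batch for as long as the coins succeed. A batch of successes exhausts $x$. Distinct columns of the class use independent coins.
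\end{proof}

Two consequences will be used constantly. The total absolute drift received from $k$ given active columns has $L^s$ norm at most $C_sk$. Among $O(n)$ given columns, all satisfy $N_x\le\log^2n$ outside a negligible event.

\begin{lemm}\label{basic}
Consider the walk with rule $q$, given any past, and an interval of $r$ columns containing the walker.
\begin{enumerate}
\item[\textup{(a)}] The exit time of the interval exceeds $t$ with probability at most $Ce^{-ct/r^2}$.
\item[\textup{(b)}] If the walker is within distance $y$ of the right end, and $k$ columns of the interval are active, it exits on the left with probability at most $C(y+k+1)/r$.
\item[\textup{(c)}] $\langle\cM\rangle_t-\sigma^2t$ is the sum of a martingale with bounded increments and of a term bounded by $C(1+n_t)$, where $n_t$ is the number of steps issued from active columns before time $t$.
\end{enumerate}
\end{lemm}

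\begin{proof}
The function $p(h^2)-h^2$ depends only on the coordinate in $\Gamma$ and has stationary mean $\sigma^2$. It therefore equals $\sigma^2+g-pg$ for a function $g$ on $\Gamma$, and (c) follows by telescoping. In the interval, the function $(h-h(X_0))^2+g$ has drift $\sigma^2$ in exhausted columns and $O(r)$ in active ones. By Lemma \ref{Nx}, the mean exit time is at most $Cr^2$, whatever the past. Iterating Markov's inequality gives (a). Optional stopping of $\cM$ gives (b).
\end{proof}

The steps made on one side of a column $x$ depend on the rest of the trajectory only through the steps touching $x$. This side can thus be run from a \emph{script}: a finite list which prescribes the steps issued from $x$, and the edges by which the walker enters $x$ from the opposite side. The run stops when the script ends or does not fit the position of the walker. We use one sequence of uniform random numbers to generate the steps on the side under consideration, the same for all scripts. There are at most $C^k$ scripts with at most $k$ steps from $x$. Given the random numbers, the true walk reproduces the run of such a script, going at most one column into the opposite side, with probability at least $c^k$.

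\subsection{Bridges}

Fix an edge $e$ from column $0$ to column $1$, and a path inside column $1$ from the head of $e$ to the tail of the next translate of $e$. The \emph{straight pass} of column $1$ consists of $e$, this path, and the translate of $e$. Straight passes of other columns are defined by shifting. A column is a \emph{cut column} of a trajectory if the only steps touching it form its straight pass.

Let $\P_+$ be the law of the walk which has just completed the straight pass of column $0$ at its first visit there. The step $e$ is counted as part of its trajectory. Set
\[
\beta=\P_+\{\text{the walk never returns to column }0\}.
\]

\begin{lemm}\label{beta0}
Assume that $\beta=0$ and that the columns $\ge x$ are fresh. Then no script for column $x$ sends the walker to $+\infty$ with positive probability. In particular $\P\{\bar X_n\to+\infty\}=0$.
\end{lemm}

\begin{proof}
Under $\P_+$, the walk can reproduce such a script in column $2$, using only column $1$ on the left. This would give $\beta>0$. On $\{\bar X_n\to+\infty\}$, the steps touching column $1$ define one of countably many scripts.
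\end{proof}

A \emph{bridge} of length $\ell\ge1$ is a path which starts at the head of $e$, avoids column $0$, and ends by completing the straight pass of column $\ell$ at its first visit to this column. Its \emph{weight} $w$ is its probability under $\P_+$. It is \emph{irreducible} if $\ell$ is its only cut column. Every bridge is, in a unique way, a concatenation of irreducible ones. Weights multiply under concatenation, since all that a bridge reads from its predecessor is the record of a cut column.

\begin{prop}\label{regen}
Assume that $\beta>0$.
\begin{enumerate}
\item[\textup{(a)}] The weight $w$ is a probability on the irreducible bridges. Under $w$, the length $L$ has a finite mean $\mu$.
\item[\textup{(b)}] Under $\P_+$, given that there is no return to column $0$, the trajectory is a concatenation of i.i.d.\ bridges with law $w$.
\item[\textup{(c)}] Consider an elliptic walk which uses the rule $q$ in the columns $\ge1$, initially fresh, and let $x_0\ge1$ be its first cut column. Then $x_0<\infty$ a.s.\ on $\{\sup\bar X=\infty\}$, and $\P\{y<x_0<\infty\}\to0$ as $y\to\infty$, uniformly over such walks. Given $x_0<\infty$, the trajectory after the straight pass of $x_0$ is as in \textup{(b)}, and is independent of what precedes.
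\end{enumerate}
\end{prop}

\begin{proof}
Let $w_\ell$ be the total weight of the bridges of length $\ell$, with $w_0=1$. At its first visit to column $\ell-1$, the walk goes on with the straight pass of $\ell$ with probability at least $c$. Hence $c\beta\le w_\ell\le1$. If $f$ is the generating function of the lengths of irreducible bridges, then $\sum w_\ell s^\ell=1/(1-f(s))$. So $f(1)=1$ and $f'(1)<\infty$, which is (a).

The probability that the walk follows given irreducible bridges $\gamma_1,\dots,\gamma_j$ and never returns to the last cut column is $\beta\prod w(\gamma_i)$. This proves (b). The same formula, preceded by the weight of an initial portion, gives the last assertion of (c).

Finally, after each straight pass of a fresh column, the walk never returns to this column with probability $\beta$. If it does return, the distance it advanced in between is finite, with a law that does not depend on the past. The further distance to the next straight pass of a fresh column has an exponential tail. A geometric number of such attempts finds a cut column, and (c) follows.
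\end{proof}

We denote by $\tau$ the number of steps of a bridge with law $w$.

\subsection{The excursion from the front}

Assume that $\beta>0$. Let $\gamma_1,\gamma_2,\dots$ be i.i.d.\ with law $w$, with lengths $L_i$ and durations $\tau_i$, and set $S_j=L_1+\dots+L_j$. Place these bridges one after the other towards the left, the cut column of $\gamma_1$ being column $0$. Give the columns $\le0$ the records that they leave. The columns of $\gamma_j$ form \emph{block} $j$, and column $x$ has \emph{depth} $1-x$. So each block begins, in order of depth, with its cut column.

Let $\P^*$ be the law of the walk which starts at the end of $\gamma_1$ in this configuration. Let $\Delta$ be the first time at which it completes the straight pass of a column $A\ge1$ at its first visit to this column. As above, $A$ has an exponential tail. Let $H\ge0$ be the largest depth reached before $\Delta$, and $J\le H$ the number of blocks entered before $\Delta$. The record of a cut column is deterministic. Hence
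\begin{equation}\label{stop}
\{J\ge j\}\ \text{ is independent of }\ (\gamma_i)_{i\ge j}.
\end{equation}

\begin{lemm}\label{fixed}
We have $\E^*[J]=1-\beta$, $\E^*[H]<\infty$, $\Delta<\infty$ a.s., and
\begin{equation}\label{fp}
(L,\tau)\overset{\rm law}{=}\big(S_J+A,\ \tau_1+\dots+\tau_J+\Delta\big).
\end{equation}
\end{lemm}

\begin{proof}
Under $\P_+$, on the event of a return to column $0$, consider the last time before this return at which the path is a bridge (possibly the empty one). The probability that the return occurs and that this bridge has $j$ irreducible factors is $\P^*\{J>j\}$. Summing over $j\ge0$ gives $\E^*[J]=1-\beta$. Wald's identity yields $\E^*[H]\le\E^*[S_J]<\infty$. Being bounded on the left before $\Delta$, the walk must move to the right, so $\Delta<\infty$.

The concatenation of $\gamma_J,\dots,\gamma_1$ and of the path up to time $\Delta$ is an irreducible bridge, since the $J$ old cut columns have been revisited. Conversely, cut an irreducible bridge at the last time, before its end, at which it is a bridge. This writes it in the above form, in a unique way and with the same weight.
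\end{proof}

\subsection{The drift of a medium}

A \emph{medium} is a half-line of columns with given records, numbered by their depth $1,2,\dots$ and divided into blocks. We need two examples.
\begin{itemize}
\item If $\beta=0$, the \emph{fresh medium} is made of the fresh columns $1,2,\dots$, each being a block.
\item If $\beta>0$, the \emph{bridge medium} is the random medium just constructed.
\end{itemize}
In the medium, the walk obeys the rule $q$. A \emph{driver} consists of initial records and an initial position outside the medium, and of a way of moving there. We only require that it is elliptic and that it a.s.\ brings the walker to the medium whenever the walker is outside. It may depend on the whole past and on the medium.

Let $T_n$ be the hitting time of depth $n$, and $I_t$ the largest depth reached by time $t$. Let $\widetilde D_t$ be the part of $D_t$ received in the medium, and $\varphi(y)$ the number of blocks that begin at a depth $\le y$. For a bridge with law $w$, let $W_n$ be the number of active columns among its $n$ rightmost ones (among all of them if $L<n$). We can now state the two main estimates. Their proofs are postponed to Section \ref{s5}.

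\begin{prop}\label{surgery}
If $\beta>0$, there is $\eps>0$ such that $\{W_n>n^{1-\eps}\}$ is negligible.
\end{prop}

\begin{prop}\label{drift}
\begin{enumerate}
\item[\textup{(a)}] For the fresh medium, there is $\lambda\in\mathbb R$ such that, uniformly over the drivers, $\max_{t\le T_n}|\widetilde D_t-\lambda I_t|=o(n)$ in $L^1$, and the mean number of active columns of depth $<n$ at time $T_n$ is $o(n)$.
\item[\textup{(b)}] For the bridge medium, there are $\lambda\in\mathbb R$, $\eps>0$ and sets of media $\Omega_n$ with negligible complements, with the following property. Uniformly over the media in $\Omega_n$ and the drivers, outside a negligible event, we have for all $t\le T_n$
\[
|\widetilde D_t-\lambda\varphi(I_t)|\le n^{1-\eps},
\]
and at most $n^{1-\eps}$ columns of depth $\le I_t$ are active at time $t$.
\end{enumerate}
\end{prop}

\section{The depth of an excursion}\label{s3}

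In this section and the next, $\beta>0$ and $\lambda$ is the constant of Proposition \ref{drift}(b). We write $\P$ for $\P^*$, and set
\[
\alpha=\frac\lambda\mu,\qquad a(n)=\P\{H\ge n\},\qquad G(n)=\P\{L\ge n\},
\]
\[
b(n)=\P\Big\{H\ge n,\ \max_{j\le J}L_j\ge n\Big\}.
\]

\begin{prop}\label{depth}
We have $\alpha>0$, and there is $c_a>0$ such that $a(n)\sim c_an^{-1-\alpha}$. Moreover $G(n)\le Ca(n)$ and $b(n)\le Cn^{-\eps}a(n)$.
\end{prop}

We start with a relation between two scales. For $y\ge n$, let $F_n(y)=\prod(1+\lambda/z)$, the product being over the depths $z\in(n,y]$ at which a block begins. For large $n$, this function is monotone and stays between two positive constants on $[n,2n]$.

\begin{lemm}\label{key}
Uniformly for $n\le m\le2n$,
\begin{equation}\label{keyeq}
m\,a(m)=n\,\E\big[F_n(m)^{-1};\,H\ge n\big]+O(n^{1-\eps})\,a(n)+O(n^{-\infty}).
\end{equation}
\end{lemm}

\begin{proof}
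Let the columns $\ge1$ follow $q$ until $\Delta$, and $p$ afterwards. This defines a driver. Put $\theta=T_m\wedge\Delta$ and, on $\{H\ge n\}$,
\[
\Theta=A+\max_{T_n\le t\le\theta}\big|D_t-D_{T_n}-\lambda(\varphi(I_t)-\varphi(n))\big| .
\]
By Proposition \ref{drift}(b), Lemma \ref{Nx} and the tail of $A$, we have $\Theta=O(n^{1-\eps})$ outside a negligible event, and $\E[\Theta^2;H\ge n]=O(n^2)$. Thus
\begin{equation}\label{Theta}
\E[\Theta;H\ge n]=O(n^{1-\eps})\,a(n)+O(n^{-\infty}).
\end{equation}
Set $Y_t=-h(X_t)$, which is the depth up to a bounded term, and $Z_t=Y_tF_n(I_t)$. When $F_n(I_t)$ changes, $Y_{t+1}=I_{t+1}+O(1)$. So, writing $\nabla$ for the increment from $t$ to $t+1$,
\[
\nabla Z=-F_n(I_t)\nabla\cM-F_n(I_t)\nabla\big(D-\lambda\varphi(I)\big)+O(1/n)\nabla\varphi(I).
\]
Sum over $T_n\le t<\theta$. Given the medium and the past at time $T_n$, the first sum has mean zero, by optional stopping. The second is $O(\Theta)$, by summation by parts, and the third is $O(1)$. Now $Z_{T_n}=n+O(1)$. Also $Z_\theta=mF_n(m)+O(1)$ if $H\ge m$, and $Z_\theta=O(A)$ otherwise. It remains to divide by $F_n(m)$, which depends only on the medium, to integrate over $\{H\ge n\}$ and to use (\ref{Theta}).
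\end{proof}

\begin{proof}[Proof of Proposition \ref{depth}]
\emph{Step 1: a polynomial lower bound.} Since $F_n(m)\le(m/n)^{|\lambda|}$, the lemma gives
\begin{equation}\label{doubling}
a(m)\ge\big((n/m)^{1+|\lambda|}-Cn^{-\eps}\big)a(n)-O(n^{-\infty}).
\end{equation}
To start an induction, we condition on the following event $\mathcal E_k$, of positive probability. The first $k$ blocks have length $1$, and the walk begins with a fixed path which stays at depths $0,\dots,k$, fills the columns of depths $1,\dots,k-1$, and then steps to depth $k+1$.

At that time, the remaining blocks form a copy of the bridge medium, and at most three columns of depths $1,\dots,k$ are active. The proof of the lemma therefore applies under $\P(\cdot\,|\mathcal E_k)$ for $n>k$, with constants independent of $k$. Put $\rho=2^{-2-|\lambda|}$ and $x_j=\P\{H\ge2^j(k+1)\,|\,\mathcal E_k\}$. Then $x_0=1$ and, for $k$ large, $x_{j+1}\ge\rho x_j-(2^jk)^{-3-|\lambda|}$. Hence $x_j\ge\rho^j/2$ for $k$ large, and $a(n)\ge cn^{-C}$.

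From now on, the terms $O(n^{-\infty})$ in (\ref{keyeq}) and (\ref{doubling}) can be absorbed in the other error terms. In particular $a(\eta n)\le C_\eta a(n)$ for each $\eta>0$.

\medskip
\emph{Step 2: positivity of $\alpha$.} If $\lambda\le0$, then $F_n\le1$, and (\ref{keyeq}) gives $2n\,a(2n)\ge(1-Cn^{-\eps})\,n\,a(n)$. So $2^ja(2^j)$ is bounded below. This contradicts $\E[H]<\infty$.

\medskip
\emph{Step 3: the length of a bridge.} If $S_J+A\ge n$, $H<\eta n$ and $A<\eta n$, then $J\geq1$, $S_{J-1}<\eta n$ and $L_J\ge(1-2\eta)n$. By (\ref{stop}) and Lemma \ref{fixed},
\[
G(n)\le a(\eta n)+Ce^{-c\eta n}+(1-\beta)\,G\big((1-2\eta)n\big).
\]
Choose $\eta<1/4$ such that $(1-\beta)(1-2\eta)^{-1-\lambda}<1$. Dividing by $a(n)$ and using (\ref{doubling}), we get, for some $\rho'<1$ and all large $n$,
\[
(G/a)(n)\le C+\rho'\,(G/a)\big((1-2\eta)n\big).
\]
Hence $G/a$ is bounded.

\medskip
\emph{Step 4: long blocks.} We claim that
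\begin{equation}\label{long}
b(r)\le Ca(r)\big(\E[H;H\ge\sqrt r]+r^{-\eps}\big).
\end{equation}
We sum over the index $j\le J$ of a block with $L_j\ge r$. By (\ref{stop}), the terms with $S_{j-1}\ge\sqrt r$ contribute at most $G(r)\E[J;H\ge\sqrt r]$.

Suppose now that $S_{j-1}<\sqrt r$. Up to negligible events, $A+1<\sqrt r$ and, by Proposition \ref{surgery}, block $j$ has at most $r^{1-\eps}$ active columns among its first $r$. When the walker enters this block, apply Lemma \ref{basic}(b) to the interval between depth $r$ and column $\lceil\sqrt r\rceil$. The exit is on the left with probability at most $Cr^{-\eps}$. These terms thus contribute at most $Cr^{-\eps}G(r)\E[J]+O(r^{-\infty})$. Steps 1 and 3 now give (\ref{long}).

\medskip
\emph{Step 5: conclusion.} By summation by parts, for $n\le m\le2n$,
\[
\Big|F_n(m)^{-1}-\Big(\frac nm\Big)^{\alpha}\Big|\le\frac Cn\Big(1+\max_{n\le y\le2n}\Big|\varphi(y)-\varphi(n)-\frac{y-n}\mu\Big|\Big).
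\]
Let $r\le n$. On $\{H\ge n\}$, except with probability $b(r)$, the block containing depth $n$ has length less than $r$. The following blocks are i.i.d., independently of these events. With $\chi(n)=n^{-1}\E\max_{j\le n}|S_j-j\mu|$, relation (\ref{keyeq}) becomes
\begin{equation}\label{rec}
\Big|a(m)-\Big(\frac nm\Big)^{1+\alpha}a(n)\Big|\le Ca(n)\Big(n^{-\eps}+\frac rn+\chi(n)\Big)+Cb(r).
\end{equation}

We use this twice. First take $r=\lceil\eta n\rceil$. Then $b(r)=o(a(n))$ by (\ref{long}), and $\chi(n)\to0$. Since $\eta$ is arbitrary, $a$ is regularly varying with index $-1-\alpha$.

Consequently $\E[H;H\ge\sqrt r]\le Cr^{-\alpha/3}$, so $b(r)\le Cr^{-\eps}a(r)$. Also $L$ has a moment of order larger than $1$, so $\chi(n)\le Cn^{-\eps}$ by Burkholder's inequality. Now take $r=\lceil n^{1-\eta}\rceil$. Regular variation gives $a(r)\le Cn^{\eta(2+\alpha)}a(n)$. For $\eta$ small, (\ref{rec}) yields
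\[
m^{1+\alpha}a(m)=n^{1+\alpha}a(n)\big(1+O(n^{-\eps})\big),\qquad n\le m\le2n .
\]
The errors are summable along powers of $2$. Hence $n^{1+\alpha}a(n)$ has a finite positive limit.
\end{proof}

\section{Total duration of a bridge}\label{s4}

In this section $\nu=(1+\alpha)/2>1/2$. We shall see in Section \ref{s6} that this is $\delta_+/2$. The following result is the key to Theorem \ref{th2}.

\begin{prop}\label{tau}
There is $c>0$ such that $\P\{\tau>t\}\sim ct^{-\nu}$.
\end{prop}

We first treat the duration $\Delta$ of a single excursion. Let $\zeta$ be the hitting time of $0$ by the process
\begin{equation}\label{limproc}
1+\sigma B_s-\frac{\alpha}{1+\alpha}\,\sigma\max_{u\le s}B_u .
\end{equation}

\begin{lemm}\label{cond}
Given $\{H\ge n\}$, the variable $(\Delta-T_n)/n^2$ converges in law to $\zeta$.
\end{lemm}

\begin{proof}
Negligible events remain negligible under the conditioning. Fix $K>1$. Since $b(\eta n)=o(a(n))$ for every $\eta$, the block containing depth $n$ has length $o(n)$ in conditional probability. Thus $\varphi(y)-\varphi(n)=(y-n)/\mu+o(n)$, uniformly on $[n,Kn]$. Put $B'_t=\cM_{T_n}-\cM_t$, and keep $Y=-h(X)$. By Proposition \ref{drift}(b), uniformly for $T_n\le t\le T_{Kn}\wedge\Delta$,
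\[
Y_t-n+\alpha(I_t-n)=B'_t+o(n).
\]
Taking the running maximum gives $(1+\alpha)(I_t-n)=\max_{T_n\le s\le t}B'_s+o(n)$. Hence
\[
Y_t=n+B'_t-\frac\alpha{1+\alpha}\max_{T_n\le s\le t}B'_s+o(n).
\]
Extend $B'$ after $T_{Kn}\wedge\Delta$ by the increments of $h$ along an independent $p$-walk. Only $O(n\log^2n)$ steps are issued from active columns. By Lemma \ref{basic}(c) and the martingale invariance principle \cite{HH}, the rescaled process $B'$ converges to $\sigma B$.

We have $Y\ge-A-C$ up to time $\Delta$, and $Y_\Delta\le C$. The process (\ref{limproc}) takes negative values immediately after $\zeta$. So $\Delta$ is squeezed between two passage times with the same limit, unless $T_{Kn}<\Delta$. This last event has conditional probability $K^{-1-\alpha}+o(1)$, and we let $K\to\infty$.
\end{proof}

\begin{lemm}\label{Delta}
There is $c_\Delta>0$ such that $\P\{\Delta>t\}\sim c_\Delta t^{-\nu}$.
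\end{lemm}

\begin{proof}
Let $0<\eta<1/4$ and $n=\lceil\eta\sqrt t\rceil$. Put $y_k=\lceil2^{-k}n\rceil$, and let $k_1$ be the last index with $y_k\ge t^{1/4}$. Outside a negligible event, $A\le t^{1/4}$ and, by Lemma \ref{basic}(a), $T_{y_{k_1}}\wedge\Delta\le\eta t/2$.

If moreover $T_n\wedge\Delta>\eta t$, there is $k<k_1$ such that the walk reaches depth $y_{k+1}$ before $\Delta$, and then spends $2^{-k-2}\eta t$ steps in an interval of $Cy_k$ columns. By Proposition \ref{depth} and Lemma \ref{basic}(a),
\[
\limsup_{t\to\infty}t^\nu\,\P\{T_n\wedge\Delta>\eta t\}\le C\sum_{k\ge0}(2^k/\eta)^{2\nu}e^{-c2^k/\eta}=:\epsilon(\eta),
\]
and $\epsilon(\eta)\to0$ as $\eta\to0$.

Let $l^-$ and $l^+$ be the lower and upper limits of $t^\nu\P\{\Delta>t\}$, and set $\psi(s)=c_as^\nu\P\{\zeta>s\}>0$. Lemma \ref{cond} gives $l^-\ge\psi(s)$ for every $s>16$, and
\[
l^+\le(1-2\eta)^{-\nu}\,\psi\big((1-2\eta)\eta^{-2}\big)+\epsilon(\eta)<\infty .
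\]
So $l^+\le(1-2\eta)^{-\nu}l^-+\epsilon(\eta)$ for small $\eta$, and we let $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{tau}]
Write $g(t)=\P\{\tau>t\}$. By Lemma \ref{basic}(a), the event $\{\tau>t,\ L<\sqrt t/\log t\}$ is negligible. With Proposition \ref{depth}, this gives the rough bound $g(t)\le t^{-\nu+o(1)}$.

We now show that one term dominates the sum in (\ref{fp}). Let $\eta>0$ be small, and put $s=t^{1-\eta}$, $N=\lceil t^{1/2+\eta}\rceil$ and $r=\sqrt s/\log t$. Each of the following events has probability $o(t^{-\nu})$.
\begin{enumerate}
\item $J>N$. Its probability is at most $a(N)$.
\item The sum of those $\tau_j$, $j\le N$, which are at most $s$ exceeds $t^{1-\eta/2}$. This sum has mean at most $t^{1/2+\eta+(1-\nu)^++o(1)}\le s$, because $\nu>1/2$. Chernoff's bound shows that the event is negligible.
\item Two of the $\tau_j$, $j\le J\wedge N$, exceed $s$. By (\ref{stop}), the probability is at most $\E[J]\,N g(s)^2\le t^{1/2+\eta-2\nu(1-\eta)+o(1)}$.
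\item $\Delta>s$, and $\tau_j>s$ for some $j\le J$. Outside a negligible event, this forces $H\ge r$ and $L_j\ge r$, by Lemma \ref{basic}(a) and (\ref{stop}). The probability is thus at most $Cr^{-2\nu-\eps}$, by the bound on $b(r)$.
\end{enumerate}
Outside these events, all the terms but the largest add up to at most $2t^{1-\eta/2}$. With $t'=t-2t^{1-\eta/2}$, we get
\[
g(t)\le\P\{\Delta>t'\}+(1-\beta)\,g(t')+o(t^{-\nu}).
\]
As $\beta>0$, this shows first that $t^\nu g(t)$ is bounded, and then that its upper limit is at most $c_\Delta/\beta$.

Conversely, $Ng(t)\to0$. By (\ref{stop}) and Bonferroni's inequality, some $\tau_j$ with $j\le J$ exceeds $t$ with probability at least $(1-\beta-o(1))g(t)$. In view of the fourth event,
\[
g(t)\ge\P\{\Delta>t\}+(1-\beta-o(1))\,g(t)-o(t^{-\nu}).
\]
Hence $t^\nu g(t)\to c_\Delta/\beta$.
\end{proof}

\section{Technical estimates}\label{s5}

This section uses only the results of Section \ref{s2} up to Lemma \ref{fixed}. In particular, all we know about the depth is that $\P^*\{H\ge r\}\le C/r$.

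\subsection{Proof of Proposition \ref{surgery}}

The idea is that a column which stays active sees little traffic, and can be turned into a cut column at a small cost.

The event $\{L>n^{\log n}\}$ is negligible, since $\E[L]<\infty$. It is therefore enough to bound by $Ce^{-n^c}$ the weight of the irreducible bridges of a given length $\ell$ with $W_n>n^{1-\eps}$. Let $k=\lfloor\eta\log n\rfloor$, where $\eta$ is chosen below. Take $\eps\le1/4$ so small that the tail in Lemma \ref{Nx} at $k$ is $o(n^{-\eps})$. By this lemma and Hoeffding's inequality, the bridges for which more than $n^{1-\eps}/2$ of the last $n$ columns have $N_x>k$ have total weight at most $Ce^{-cn^{1-2\eps}}$.

Call $x$ \emph{light} if at most $k$ steps of the bridge are issued from the columns $x\pm2$. A column which is active at the end and has $N_x\le k$ is light. So each remaining bridge has at least $n^{1-\eps}/11$ light columns in $\mathcal C$, where $\mathcal C$ is the trace on $[4,\ell-4]$ of one of the five classes modulo $5$.

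Fix $\mathcal C$, and call $\{x-1,x,x+1\}$, $x\in\mathcal C$, the \emph{windows}. Among all bridges of length $\ell$, condition on the complete lists of steps touching each column outside the windows. This determines which $x\in\mathcal C$ are light, and the sequences of edges by which the two sides of each window are crossed. A \emph{filling} of a window is a chronological list of the steps touching it, compatible with these two sequences. It starts with an entrance from the left and ends with an exit to the right.

Any choice of one filling per window produces a bridge. Indeed, follow the lists from the starting point. The walk cannot get stuck, since adjacent lists agree on the crossings of their common boundary. When it leaves column $\ell$, the rightmost list has been used up. So has the list to its left, whose last step crosses their common boundary, and so on.

The weight of the bridge factorizes over the windows. Indeed, when the walker is in a column, the current records of its neighbours are determined by their lists and by the numbers of crossings made so far. So the probabilities of the steps issued from $x-2,\dots,x+2$ depend only on the filling at $x$ and on the conditioning. The sum of the corresponding factor over all fillings is at most $1$: the steps from $x\pm2$ contribute at most $1$, and the steps from the window give the probabilities of disjoint events for the walk in the window run with the prescribed entrances.

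If $x$ is light, consider the following filling. Column $x-1$ sends the walker back through the prescribed edges, until its last entrance from the left. The walker then makes the straight pass of $x$. Afterwards, column $x+1$ sends it to the right through the prescribed edges. This takes at most $Ck$ steps, so its factor is at least $\kappa^{Ck}$, which is larger than $n^{-1/2}$ if $\eta$ is small.

Thus the light columns of $\mathcal C$ are cut columns independently, each with conditional probability at least $n^{-1/2}$. The bridges of length $\ell$ have total weight at most $1$. So the remaining irreducible ones have weight at most $5(1-n^{-1/2})^{n^{1-\eps}/11}$. \qed

\medskip
Let $W$ be the total number of active columns of a bridge with law $w$. Since $\P\{W>n^{1-\eps}\}\le\P\{L>n\}+O(n^{-\infty})\le C/n$, we obtain
\begin{equation}\label{Wmom}
\E[W^s]<\infty\quad\text{for some }s>1 .
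\end{equation}

\subsection{Columns are exhausted behind the walker}

From now on we treat the two media together. In both, the blocks are i.i.d.\ with finite mean length, and each begins with a column whose record is deterministic and which is not full. Once the walker enters a block for the first time, the previous blocks and the driver together form a driver for the rest of the medium.

For a given medium, let $\pi_x(r)$ be the supremum over the drivers of the probability that column $x$ is still active when the walker first gets $r$ columns deeper than $x$. Set
\[
\xi(r)=\E\sum_{x\in\text{block }1}\pi_x(r).
\]
The corresponding expectation for any other block is at most $\xi(r)$.

\begin{lemm}\label{clean}
We have $\xi(r)\to0$ for the fresh medium, and $\xi(r)\le Cr^{-\eps}$ for the bridge medium.
\end{lemm}

\begin{proof}
Given the records, let $f_x$ be the probability that some script with at most $k$ steps from $x$ takes the walker $r$ columns deeper than $x$. By Lemma \ref{Nx},
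\begin{equation}\label{pif}
\pi_x(r)\le Ce^{-ck}+f'_x,\qquad f'_x=f_x\,\mathbf 1_{\{x\text{ is active in the medium}\}} .
\end{equation}
For the fresh medium, Lemma \ref{beta0} shows that $f_x\to0$ as $r\to\infty$ with $k$ fixed. This proves the first assertion.

For the bridge medium, let $\mathcal R$ be the event that there is no return to column $0$. Under $\P_+(\cdot\,|\mathcal R)$, the final records are those of i.i.d.\ bridges. Computing $f'_x$ from these records, the ergodic theorem gives
\begin{equation}\label{erg}
\E\sum_{x\in\text{block }1}f'_x=\mu\lim_{n\to\infty}\frac1n\sum_{r+1<x\le n}\E_+[f'_x\,|\,\mathcal R].
\end{equation}

Fix $x>r+1$. On $\mathcal R$, if $x$ is active at the end and $N_x\le k$, the trajectory itself provides a script with at most $k$ steps from $x$. Moreover, $f_x$ is the conditional probability that the unused random numbers of the left side allow a second such script to reach $x-r$. Joining the two scripts,
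\[
\E_+[f'_x;\mathcal R]\le Ce^{-ck}+\sum_{\mathfrak s}\P_+(E_{\mathfrak s}).
\]
Here $\mathfrak s$ runs over the scripts with at most $2k$ steps from $x$. The event $E_{\mathfrak s}$ is that the walk reaches $x$ before column $0$, and that the left side, run from $\mathfrak s$ from then on, reaches $x-r$.

The true walk reproduces $\mathfrak s$ with probability at least $c^k$. Hence $\P_+(E_{\mathfrak s})\le C^k\P_+(E)$, where $E$ is the event that the walk visits $x$ and later $x-r$, before visiting $0$ or $x+2$. On $E$, consider the last time, before this visit to $x-r$, at which the path is a bridge (possibly empty). The walker is then in a column $x-i$ with $i\ge-1$. The excursion that follows has $A\ge i$ and reaches depth $r-i$. Therefore
\[
\P_+(E)\le\sum_{-1\le i\le\sqrt r}\P^*\{H\ge r-i\}+\sum_{i>\sqrt r}\P^*\{A\ge i\}\le Cr^{-1/2}.
\]
With (\ref{pif}) and (\ref{erg}), we get $\xi(r)\le Ce^{-ck}+C^kr^{-1/2}$. It remains to take for $k$ a small multiple of $\log r$.
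\end{proof}

\subsection{The medium forgets the driver}

At the first entrance into block $j+1$, let $\cD_j$ be the value of $\widetilde D$, and $U_j$ the number of active columns in the first $j$ blocks. For a given medium $\omega$, with extrema taken over the drivers, set
\[
d_j=\sup\E_\omega[\cD_j],\qquad\osc_j=d_j-\inf\E_\omega[\cD_j],\qquad u_j=\sup\E_\omega[U_j].
\]
These depend only on the first $j$ blocks. By Lemma \ref{Nx}, they are bounded by $C$ times the number of initially active columns in these blocks.

\begin{lemm}\label{forget}
There is $\lambda\in\mathbb R$ such that $|\E[d_j]-\lambda j|+\E[\osc_j]+\E[u_j]$ is $o(j)$ for the fresh medium, and $O(j^{1-\eps})$ for the bridge medium.
\end{lemm}

\begin{proof}
Clearly $\E[u_j]\le r+j\xi(r)$. Taking $r=\lceil\sqrt j\rceil$ settles the case of $u_j$.

\medskip
\emph{A coupling.} Fix the medium, two drivers and a large integer $K$. We couple the two walks from their first entrance into the medium. With probability at least $c(K)>0$, both move inside the first column to the same vertex, and then follow the same path, which stays at depths $1,\dots,K+2$, fills the columns of depths $2,\dots,K+1$ and ends at depth $3$. Otherwise the coupling \emph{fails}. After a failure, the walks go on independently.

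If there is no failure, the records at depths $\ge2$ are now the same for both walks. At each stage, let $z\ge K$ be the largest integer such that the columns of depths $3,\dots,z$ are exhausted, and call these columns the \emph{buffer}. We proceed as follows.
\begin{itemize}
\item When the walkers are at the same vertex deeper than $z$, they have the same step distribution, and we move them together.
\item When they are at the same vertex of the buffer, we run each of them until it enters depth $z+1$, and we couple optimally the two entrance edges. We call this a \emph{trial}. The coupling fails if the edges differ.
\end{itemize}
The columns of depths $2,\dots,z+1$ are full. So a trial does not modify the records at depths $\ge2$, which remain identical.

We claim that a trial fails with probability at most $C\rho^z$, for some $\rho<1$. In the buffer, both walks are $p$-walks, and can be kept together until they leave it. Suppose that they leave it towards depth $2$. For edges $e_1,e_2$ leading one column deeper, let $Q_y(e_1,e_2)$ be the probability that the $p$-walk, having entered depth $y$ by $e_1$, first enters depth $y+1$ by $e_2$, and does so before visiting depth $2$. Decompose according to the last entrance into the buffer from depth $2$. Whatever the driver, the law of the edge entering depth $z+1$ is a mixture of the normalized rows of $Q_3\cdots Q_z$.

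All the entries of the $Q_y$ lie in $[c,1]$. Birkhoff's contraction theorem \cite[Chapter 3]{Sen} states that the normalized rows of a product of $k$ such matrices differ by at most $C\rho^k$, with $\rho<1$ depending only on $c$. The claim follows.

A successful trial is followed by a step from the active column of depth $z+1$. By Lemma \ref{Nx}, the mean number of trials with a given $z$ is bounded. So, once $z\ge y$, the conditional probability of any later failure is at most $C\rho^y$. Fixing $K$ large, we find that the coupling never fails with probability at least $c_0>0$, uniformly in the medium and the drivers.

\medskip
\emph{The oscillation.} Let $y\ge K$, let $r\ge1$ satisfy $y\,\xi(r)\le c_0/4$, and put $j_0=y+r+1$. Let $\mathcal G$ be the set of media for which the sum of $\pi_x(r)$ over the columns of depth $\le y$ is at most $c_0/2$. It depends only on the first $j_0$ blocks, and has probability at least $1/2$.

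For a medium in $\mathcal G$, with probability at least $c_0/2$, the walkers enter block $j_0+1$ while still coupled and with $z\ge y$. In this case they receive the same drift from the later blocks, unless the coupling fails. In all cases, they go on as two driven walks in the medium deprived of its first $j_0$ blocks. Denoting by $\osc'$ the oscillation for this shifted medium, and by $S_j$ the length of the first $j$ blocks, we get for $j>j_0$
\[
\osc_j\le CS_{j_0}+C\rho^yS_j+\Big(1-\frac{c_0}2\mathbf 1_{\mathcal G}\Big)\osc'_{j-j_0}.
\]
Now $\osc'_{j-j_0}$ is independent of $\mathcal G$. Taking expectations and iterating,
\[
\E[\osc_j]\le C(j_0+\rho^yj).
\]
This is $o(j)$, since $y$ is arbitrary. For the bridge medium, we may take $y=\lceil\log^2j\rceil$ and $r=\lceil\sqrt j\rceil$, which gives $O(\sqrt j)$.

\medskip
\emph{The mean.} Split the medium into \emph{groups} of $m$ blocks. The drift received from a group, up to the first entrance into the next one, has conditional mean within $\osc_m$ of $d_m$, both being computed for this group. Whatever the group delivers later has conditional mean at most $Cu_m$ in absolute value. So, for all $m$ and $m'$,
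\[
\Big|\frac{\E[d_{mm'}]}{mm'}-\frac{\E[d_m]}m\Big|\le\frac{\E[\osc_m+Cu_m]}{m}.
\]
Exchanging $m$ and $m'$ shows that $\E[d_m]/m$ is a Cauchy sequence. Its limit $\lambda$ is approached at the stated rate.
\end{proof}

\subsection{Proof of Proposition \ref{drift}}

We again use groups of $m$ blocks. The superscript $(l)$ refers to the quantities $\cD_m,U_m,d_m,\osc_m,u_m$ of the $l$-th group. Suppose that at time $t\le T_n$ the walker has passed exactly $i$ groups. Then $\varphi(I_t)=mi+O(m)$, and $\widetilde D_t$ is the sum of three terms:
\begin{itemize}
\item the sum $\sum_{l\le i}\cD^{(l)}$;
\item the drift received later from the $\sum_{l\le i}U^{(l)}$ columns left active in these groups;
\item the drift received from the current group.
\end{itemize}

\emph{Proof of \textup{(a)}.} Keep $m$ fixed. The $\cD^{(l)}$ are bounded in $L^2$, with conditional means within $\osc_m$ of $d_m$. By Doob's inequality and Lemma \ref{Nx},
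\[
\E\max_{t\le T_n}|\widetilde D_t-\lambda I_t|\le C\,\frac nm\big(|d_m-\lambda m|+\osc_m+u_m\big)+C_m\sqrt n .
\]
We conclude with Lemma \ref{forget}, which also gives the bound on the number of active columns.

\medskip
\emph{Proof of \textup{(b)}.} Let $\eps_0<1/2$ be an exponent valid in Proposition \ref{surgery} and Lemma \ref{forget}. Put $m=\lfloor n^{\eps_0/4}\rfloor$ and $\bar w=mn^{1-\eps_0}$. Outside a negligible set of media, each of the first $n$ blocks has $W_n\le n^{1-\eps_0}$. Each group then has at most $\bar w$ active columns of depth $\le n$. For the groups lying entirely at depths $\le n$, the variables $d^{(l)}$, $\osc^{(l)}$ and $u^{(l)}$ are thus bounded by $C\bar w$.

Replace these variables by zero when they exceed this bound. By (\ref{Wmom}), their $L^s$ norms are $O(m)$ for some $s>1$. So truncation changes their means by at most $Cm(m/\bar w)^{s-1}$. The truncated variables are i.i.d.\ in $l$, with variance at most $C\bar wm$. By Bernstein's inequality, their partial sums for $l\le n/m$ stay within $n^{1-\eps_0/4}$ of their means, outside a negligible set. With Lemma \ref{forget}, we obtain a set $\Omega_n$ with negligible complement on which
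\[
\Big|\sum_{l\le i}(d^{(l)}-\lambda m)\Big|+\sum_{l\le i}\big(\osc^{(l)}+u^{(l)}\big)\le n^{1-\eps}
\]
whenever the first $i$ groups lie at depths $\le n$.

Fix a medium in $\Omega_n$ and a driver. If group $l$ has $n_l$ active columns, then $\cD^{(l)}$ and $U^{(l)}$ have $L^s$ norms at most $C_sn_l$, for every $s$. Over the groups lying at depths $\le n$, we have $\sum n_l^2\le\bar wn$. Subtract the conditional means and apply Burkholder's inequality \cite{HH}. The maxima of the two resulting martingales have $L^s$ norms at most $C_s\sqrt{\bar wn}\le C_sn^{1-3\eps_0/8}$. Since $s$ is arbitrary, outside a negligible event,
\[
\Big|\sum_{l\le i}\cD^{(l)}-\lambda mi\Big|+\sum_{l\le i}U^{(l)}\le n^{1-\eps}
\]
for all such $i$. At time $t$, the number of active columns of depth $\le I_t$ is at most $\sum_{l\le i}U^{(l)}+\bar w$. Outside a negligible event, the last two terms of $\widetilde D_t$ are at most $C\log^2n$ times this bound. \qed

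\section{Proof of the theorems}\label{s6}

\subsection{Proof of Theorem \ref{th1}}

We need (\ref{delta}) in a uniform version. Call \emph{setting} any elliptic walk which starts in column $0$, with arbitrary records on the left and fresh columns $\ge1$, uses the rule $q$ in columns $1,\dots,n$, and a.s.\ comes to these columns whenever it is outside them. Define $R_n$ as in the introduction. Let $V_n$ be the number of active columns among $1,\dots,n$ at the end of the round trip.

\begin{prop}\label{round}
There is a number $\delta_+$ such that $|\E[R_n]-n\delta_+|+\E[V_n]=o(n)$, uniformly over the settings. If $\beta=0$, then $\delta_+$ is the constant $\lambda$ of the fresh medium, and $\delta_+\le1$. If $\beta>0$, then $\delta_+=1+\alpha>1$.
\end{prop}

\begin{proof}
Assume first that $\beta=0$. By Proposition \ref{drift}(a), the outward journey collects a mean drift $\lambda n+o(n)$ and leaves $o(n)$ active columns on average. By Lemma \ref{Nx}, the return journey adds $o(n)$. Now take the $p$-walk as driver, so that $\widetilde D=D$. Then $\E[D_{t\wedge T_n}]=\E[h(X_{t\wedge T_n})]-h(X_0)\le n+C$. Letting $t\to\infty$ by dominated convergence gives $\lambda\le1$.

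Assume now that $\beta>0$. Prolong the outward journey by an auxiliary walk, with independent randomness, which uses $q$ in all the columns $\ge1$ and $p$ elsewhere. Let $x_0$ be the first cut column of the resulting trajectory. Let $\gamma_1,\gamma_2,\dots$ be the bridges that follow, and $k$ the number of those whose cut column is at most $n$. By Proposition \ref{regen} and the renewal theorem, $x_0$ and $n-x_0-S_k$ are tight, and $k/n\to1/\mu$ in probability, uniformly over the settings. The columns outside these $k$ bridges therefore contribute $o(n)$ in probability to $R_n$ and $V_n$.

By Proposition \ref{tau}, $\E[\tau^s]<\infty$ for some $s\in(\frac12,1)$. So $\tau_1+\dots+\tau_j=o(j^{1/s})$ a.s. Azuma's inequality gives $\cM_t=O(\sqrt{t\log t})$ a.s.\ under $\P_+$, hence also given that there is no return. The drift received along the first $j$ bridges is thus $S_j+o(j)$ a.s. The outward journey collects $n+o(n)$.

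For each fixed $j\le n$, the sequence $\gamma_j,\dots,\gamma_1$, followed by independent copies, is distributed as the bridge medium. Outside a negligible event, all these media belong to $\Omega_{n+1}$, and in particular the one with $j=k$. Proposition \ref{drift}(b) holds for every driver. So the first crossing of these $k$ blocks on the way back collects $\lambda k+O(n^{1-\eps})$, and leaves $O(n^{1-\eps})$ active columns. These contribute $o(n)$ afterwards.

Hence $R_n/n\to1+\alpha$ and $V_n/n\to0$ in probability, uniformly. Both variables are bounded in $L^2$.
\end{proof}

If $\delta_+\le1$, then $\beta=0$, and $\P\{\bar X_n\to+\infty\}=0$ by Lemma \ref{beta0}. If $\delta_+>1$, then $\beta>0$, so escape to $+\infty$ has positive probability. By Proposition \ref{regen}(c), it then occurs a.s.\ on $\{\sup\bar X=\infty\}$. The same holds on the left. An elliptic walk either tends to $\pm\infty$ or visits every vertex infinitely often. This gives all the assertions on recurrence and transience.

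It remains to prove continuity. Fix $q$ and $\eta>0$, and choose $m$ such that
\[
|\E[R_m]-m\delta_+(q)|+\E[V_m]\le\eta m
\]
in every setting. By ellipticity, the number of steps issued from columns $1,\dots,m$ during a round trip has a mean bounded in terms of $m$. Replace $q$ by a rule $q'$ in these columns, and couple the two walks until their first disagreement. If $q'$ is close enough to $q$, we see that the above inequality holds for $q'$ in every setting, with the same number $\delta_+(q)$ and with $2\eta$ in place of $\eta$.

Now consider, for $q'$, a round trip through $jm$ columns, and split them into $j$ stretches of length $m$. Each stretch undergoes its own round trip, in some setting. The drift it delivers afterwards has mean at most $2C\eta m$ in absolute value. Thus $|\E[R_{jm}]-jm\,\delta_+(q)|\le C\eta jm$. Letting $j\to\infty$ gives $|\delta_+(q')-\delta_+(q)|\le C\eta$. \qed

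\begin{rema}\label{cookies}
For a cookie walk, $\E[R_n]$ is the mean total drift of the cookies eaten in columns $1,\dots,n$. Since $\E[V_n]=o(n)$, all but $o(n)$ of them are eaten on average. So $\delta_+=-\delta_-$ is the mean total drift of the cookies in a column. For the walk of \cite{BS2}, this gives $\delta_+=\sum_i(2p_i-1)$, and our $\alpha$ and $\nu$ are the parameters of that paper.
\end{rema}

\subsection{Proof of Theorem \ref{th2}}

Conditionally on $\{\bar X_n\to+\infty\}$, the trajectory consists of a finite initial portion followed by i.i.d.\ bridges. We may ignore the initial portion. By Propositions \ref{depth}, \ref{tau} and \ref{round},
\[
\P\{\tau>t\}\sim ct^{-\nu},\qquad\P\{L>t\}\le Ct^{-2\nu},\qquad\nu=\delta_+/2 .
\]
Let $k(n)$ be the number of bridges completed by time $n$. The three variables $\bar X_n$, $\max_{i\le n}\bar X_i$ and $\inf_{i\ge n}\bar X_i$ lie between $S_{k(n)}$ and $S_{k(n)+1}+1$. We use the classical description of domains of attraction \cite[Chapter XVII]{Fe}.

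If $\nu<1$, then $(\tau_1+\dots+\tau_j)/j^{1/\nu}$ converges in law to a positive multiple of $\cS_\nu$. By inversion, $k(n)/n^\nu$ converges to a positive multiple of $\cS_\nu^{-\nu}$. If $\nu=1$, then $(\tau_1+\dots+\tau_j)/(j\log j)$ converges in probability to a positive constant, and so does $k(n)(\log n)/n$. Since $S_j/j\to\mu$ a.s., the first two assertions follow.

If $\nu>1$, put $v=\mu/\E[\tau]$. Then $k(n)/n\to1/\E[\tau]$ a.s., and the duration of the bridge in progress at time $n$ is tight. So, up to a tight error,
\[
\bar X_n-vn=\sum_{i\le k(n)}(L_i-v\tau_i).
\]
The summands are i.i.d.\ and centred. Their left tail is equivalent to a positive multiple of $t^{-\nu}$, and their right tail is $O(t^{-2\nu})$. With $j$ terms, the sum thus converges to a positive multiple of $-\cS_\nu$ on the scale $j^{1/\nu}$ if $\nu<2$. It converges to a non-degenerate Gaussian law on the scale $\sqrt{j\log j}$ if $\nu=2$, and on the scale $\sqrt j$ if $\nu>2$. The functional form of these limit theorems allows us to substitute $k(n)$ for $j$. \qed

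\subsection{Proof of Theorem \ref{th3}}

The walk is recurrent, so each half-line is a fresh medium driven by the other. Let $Y^n$ and $B^n$ be the processes $h(X)-h(X_0)$ and $\cM-\cM_0$, with time divided by $n$ and space by $\sigma\sqrt n$. Fix $K$. By Propositions \ref{drift}(a) and \ref{round}, until $Y^n$ leaves $[-K,K]$,
\begin{equation}\label{approx}
Y^n_t=B^n_t+\delta_+\max_{s\le t}Y^n_s+\delta_-\min_{s\le t}Y^n_s+o(1),
\end{equation}
uniformly in probability.

Consider a time interval on which $Y^n$ is positive. The running minimum is constant there. If the running maximum increases, apply (\ref{approx}) between the first and the last times at which it does. The increase is at most $(1-\delta_+)^{-1}$ times the oscillation of $B^n$, up to $o(1)$. A symmetric bound holds when $Y^n$ is negative. Cut an arbitrary interval at its first and last changes of sign. We find that the oscillation of $Y^n$ on it is at most $C$ times that of $B^n$, up to $o(1)$.

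By Doob's inequality, $\max_{t\le T}|B^n_t|$ is tight. So $Y^n$ stays in $[-K,K]$ up to time $T$ with probability close to $1$ when $K$ is large. Only $O(\sqrt n)$ steps are then issued from active columns, in probability. By Lemma \ref{basic}(c), $B^n$ converges to a standard Brownian motion, and the oscillation bound shows that $Y^n$ is tight, with continuous limit points.

Any limit point $(Y,B)$ satisfies (\ref{bmpe}). The martingale property passes to the limit, so $B$ is a Brownian motion in the filtration of the pair. Chaumont and Doney \cite{CD} proved that, for $\delta_+<1$ and $\delta_-<1$, equation (\ref{bmpe}) has a pathwise unique solution, adapted to the filtration of $B$. This identifies the limit. \qed

\end{document}
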